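\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\let\le\leqslant
\let\ge\geqslant
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{No-$(d+1)$-on-a-hyperplane problem for large constant $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
What is the largest subset of the grid $[n]^d$ in general position, that is, with no $d+1$ points on a hyperplane? For $d=2$ this is Dudeney's no-three-in-line problem. We prove that for every fixed $d\ge350$ and all sufficiently large $n$ the answer is exactly $dn$. The proof combines a reweighted random greedy process with Ball's cube slicing theorem and a switching argument.
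\end{abstract}

\maketitle

\section{Introduction}

A subset of $\RR^d$ is in \emph{general position} if no hyperplane contains $d+1$ of its points. Let $g_d(n)$ be the largest size of such a subset of the grid $[n]^d$. Since $n$ parallel hyperplanes cover the grid, $g_d(n)\le dn$. The moment curve modulo a prime, a construction going back to Erd\H{o}s (see \cite{Roth,BMP}), gives $g_d(n)\ge(1-o(1))n$.

Determining $g_2(n)$ is Dudeney's century-old \emph{no-three-in-line} problem \cite{Dud}. Hall, Jackson, Sudbery, and Wild \cite{HJSW} proved that $g_2(n)\ge(1.5-o(1))n$. This was surpassed only very recently: Prellberg \cite{Pre} gave a computer-assisted proof of the constant $1.505$, adapting a method from \cite{Git}, and he records claims of constants up to about $1.545$. A heuristic of Guy and Kelly \cite{GuyK} predicts that the upper bound $2n$ is not attained for large $n$. As far as we know, the asymptotic behaviour of $g_d(n)$ has not been determined for any $d\ge2$.

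Much more is known when extra points are allowed. Following Brass and Knauer \cite{BK}, let $f_{k,d,t}(n)\le kn^{d-t}$ be the largest size of a subset of $[n]^d$ with at most $k$ points on each $t$-dimensional flat, so that $g_d=f_{d,d,d-1}$. After work of Kov\'acs, Nagy, and Szab\'o \cite{KNS}, Grebennikov and Kwan \cite{GK} showed that $f_{k,2,1}(n)=kn$ for $n\ge k\ge10^{37}$, and that the trivial bound is asymptotically sharp in every dimension as $k\to\infty$. Ghosal, Goenka, Grebennikov, Keevash, Kwan, and Pham \cite{Six} extended the first result to all $k\ge3$ and the second to all $k\ge d+1$, for large $n$ (see also \cite{GGK}).

These methods stop at $k=d+1$ for a reason. For $k>d$, almost all forbidden tuples in a random set of the target size come from boundedly many directions, and the others can be deleted. For $k=d$, every dyadic scale of directions contributes equally, and a typical point lies in $\Theta(\log n)$ forbidden tuples. The general position problem is of this critical type in every dimension. We solve it in all sufficiently high dimensions.

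\begin{theorem}\label{main}
Let $d\ge350$, and let $n$ be sufficiently large in terms of $d$. Then $[n]^d$ contains $dn$ points with no $d+1$ on a hyperplane. That is, $g_d(n)=dn$.
\end{theorem}

To our knowledge, the best previous lower bound in these dimensions was $(1-o(1))n$. No set that stays in general position modulo a prime $q\sim n$ can beat that bound, since by a theorem of S.~Ball \cite{SBall} it has at most $q+1$ points. We obtain nothing new in the plane. In fact we expect that a large lower bound on $d$ is necessary in Theorem~\ref{main}: a Guy--Kelly type heuristic suggests that $dn$ is first attained in a dimension somewhat above $200$ (see Section~\ref{sec:remarks}).

\subsection{Proof ideas}
Most of the work goes into a robust form of the following approximate statement.

\begin{theorem}\label{approx}
If $d\ge350$ and $n$ is sufficiently large, then $g_d(n)\ge dn-n^{1-1/d^5}\log n$.
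\end{theorem}

The starting point is that the constant in front of the troublesome logarithm decays superexponentially with $d$. The logarithm is familiar from Katznelson's count of singular integer matrices \cite{Kat}. Using K.~Ball's cube slicing theorem \cite{KBall}, we bound the constant by $d(4\pi\ee^3/d)^{d/2}$. One can therefore hope that a random greedy process places almost $dn$ points while an $n^{-\varepsilon}$ fraction of the grid stays available, for a tiny $\varepsilon$.

General theorems on such processes, such as that of Bennett and Bohman \cite{BB}, do not suffice. Their codegree conditions fail on hyperplanes with short normal vectors, and we need to run the process until the axis-parallel hyperplanes are nearly full. We give each available point a weight, which grows so as to compensate exactly for the risk that the point is lost. Such martingale weights go back at least to Johansson \cite{Joh}. They also drive the recent planar constructions \cite{Git,Pre}, which are the closest precedents for our process; in particular, dividing out the effect of a single line and estimating products of weights both appear in \cite{Pre}. As in \cite{GK}, we treat three ranges of hyperplanes differently, and as in \cite{Six}, each of the heaviest ones is replaced by several constraints of capacity one.

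To reach exactly $dn$ we use random switches, controlled through spreadness and moments. This follows the planar strategy of \cite{Six}, which builds on Simkin and Luria \cite{SL}. Our switches replace $d-1$ points by $d$ points. Criticality creates a new difficulty here: we can only guarantee that a polynomially small fraction of the switches are legal. We find them by following, throughout the process, ``ghost'' points that ignore the axis-parallel constraints.

Section~\ref{sec:prelim} contains tools and lattice point estimates. We prove Theorem~\ref{approx} in Section~\ref{sec:approx} and Theorem~\ref{main} in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
Fix $d\ge350$ and let $n\to\infty$. Implicit constants may depend on $d$, and logarithms are natural. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $O_A(n^{-A})$ for every $A$. Put $V=[n]^d$. For a flat $F$ we write $|F|=|F\cap V|\le n^{\dim F}$, and sums over $F$ run over $F\cap V$. Spans of point sets are affine. A \emph{slice} is a hyperplane $\{x:x_i=c\}$ with $c\in[n]$. We use the parameters
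\begin{gather*}
p=dn^{1-d},\qquad M=n^{1/(3d)},\qquad \gamma=M^{-1/2},\qquad \delta=\gamma^{1/5},\\
K=n^{2/d^3},\qquad \tau=n^{-1/d^5},\qquad \lambda=d^{-8},\qquad L=n^{8\lambda}.
\end{gather*}
They satisfy
\begin{equation}\label{eq:param}
K^{10d}\le\gamma^{-1/2},\qquad \delta=o(\tau),\qquad L\le K,\qquad \tau L^{2d+1}=o(1).
\end{equation}

We will consider bounded processes $Y_t$, run up to a stopping time $T\le1$, of the following kind. There are finitely many types of events, and no two events occur simultaneously. An event of type $y$ occurs at a bounded predictable rate $w_t(y)$ and changes $Y$ by a predictable amount $\Delta_t(y)$. Between events $Y$ is differentiable. The \emph{drift} of $Y$ is its derivative plus $\sum_yw_t(y)\Delta_t(y)$. Subtracting the integral of the drift from $Y_t-Y_0$ leaves the \emph{martingale part} of $Y$. We call $\sum_yw_t(y)|\Delta_t(y)|$ the \emph{activity} of $Y$. The continuous-time form of Freedman's inequality \cite[Lemma 2.1]{vdG} gives the following.

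\begin{proposition}\label{freedman}
If the jumps of $Y$ have size at most $a$ and its activity is always at most $b$, then its martingale part reaches absolute value $s$ with probability at most $2\exp(-s^2/(2a(b+s)))$.
\end{proposition}

Call $Y$ \emph{tame} if its jumps are $O(K^{3d}\gamma)$ and its activity is $O(K^{4d})$. By \eqref{eq:param}, the martingale part of a tame process w.v.h.p.\ stays smaller than $\delta$ in absolute value.

The next proposition is a standard moment argument (compare the weight systems of \cite{KSSS}). For a finite set $\Omega$ and $\pi:\Omega\to[0,1]$, write $\pi^U=\prod_{u\in U}\pi(u)$. A random set $R\subseteq\Omega$ is \emph{$\pi$-spread} if $\PP[U\subseteq R]=O_{|U|}(\pi^U)$ for all $U\subseteq\Omega$.

\begin{proposition}\label{moment}
Let $R$ be $\pi$-spread and let $Q=\sum_ic_i\one[U_i\subseteq R]$, where $c_i\ge0$ and $|U_i|=O(1)$. Suppose that $\sum_ic_i\pi^{U_i\setminus W}=O_{|W|}(\beta)$ for every $W\subseteq\Omega$. Then for each fixed $\varepsilon>0$, w.v.h.p.\ $Q\le n^\varepsilon\beta$.
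\end{proposition}
\begin{proof}
Expand $Q^k$ and sum over the indices from last to first, taking $W$ to be the union of the preceding sets $U_i$. This gives $\EE Q^k=O_k(\beta^k)$. Now apply Markov's inequality with $k$ large.
\end{proof}

We need four facts from convexity and the geometry of numbers. Write $\ell_1\le\dots\le\ell_r$ for the Euclidean successive minima of a lattice of rank $r\le d$.

\begin{proposition}\label{facts}\leavevmode
\begin{enumerate}
\item[(a)] Every hyperplane section of $[0,1]^d$ has $(d-1)$-volume at most $\sqrt2$ \cite{KBall}.
\item[(b)] A lattice of rank $r$ has $O(\prod_i(1+H/\ell_i))$ vectors of norm at most $H$. Its Voronoi cell has diameter $O(\ell_r)$, and its dual contains a non-zero vector of norm $O(1/\ell_r)$ \cite{Cas,Henk}.
\item[(c)] For primitive $\xi\in\ZZ^q$, the lattice $\xi^\perp\cap\ZZ^q$ has determinant $|\xi|$, and its dual is the orthogonal projection of $\ZZ^q$ to $\xi^\perp$.
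\item[(d)] There are $O(D^d)$ primitive sublattices of $\ZZ^d$ of rank two and determinant at most $D$ \cite{Sch}.
\end{enumerate}
\end{proposition}

The \emph{height} $h(F)$ of a rational hyperplane $F$ is the Euclidean norm of its primitive normal vector. We call $F\subseteq\RR^d$ \emph{short} if $h(F)\le M$, and we put $\mu(F)=\sqrt2\,d/h(F)$. Each point of $V$ lies on $O(M^d)=O(n^{1/3})$ short hyperplanes.

\begin{lemma}\label{planes}
Let $x\in V$.
\begin{enumerate}
\item[(a)] If $2\le q\le d$ and a hyperplane $F\subseteq\RR^q$ is spanned by points of $[n]^q$, then $h(F)=O(n^{q-1})$ and $|F\cap[n]^q|=O(n^{q-1}/h(F))$.
\item[(b)] Every short hyperplane satisfies $p|F|\le(1+o(1))\mu(F)$.
\item[(c)] For $H\ge1$, we have $\sum_{F\ni x,\,h(F)\le H}\mu(F)^d/d!\le d^{-9}\log H+O(1)$.
\item[(d)] The sum of $(p|F|)^d/d!$ over all hyperplanes $F\ni x$ spanned by points of $V$ is at most $((d-1)d^{-9}+o(1))\log n$.
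\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $F$ has $m\ge q$ grid points, their convex hull can be triangulated into at least $m-q+1$ lattice simplices. Each has volume at least $h(F)/(q-1)!$, and the total volume is $O(n^{q-1})$.

(b) Put $n'=n/\log n$. Call a primitive vector $\xi$ \emph{round} if $\ell_{d-1}(\xi^\perp\cap\ZZ^d)\le n'$. If $F$ has a round normal, then the Voronoi cells in $F$ of the points of $F\cap V$ (with respect to $F\cap\ZZ^d$) lie in a cube of side $n+O(n')$. Each has volume $h(F)$, so Proposition~\ref{facts}(a) gives $p|F|\le(1+o(1))\mu(F)$. Short normals are round, because the vectors $\xi_j\mathbf e_i-\xi_i\mathbf e_j$ span $\xi^\perp$.

(c) Comparison with an integral bounds the sum by $c_d\log H+O(1)$, where, by Stirling's inequality,
\[
c_d=\frac{(\sqrt2\,d)^d}{d!}\cdot\frac{\pi^{d/2}}{\Gamma(d/2)}\le\Big(\frac{4\pi\ee^3}{d}\Big)^{d/2}\le\Big(\frac{253}{d}\Big)^{d/2}.
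\]
The function $\frac d2\log(d/253)-9\log d$ is increasing for $d\ge350$, and at $d=350$ it exceeds $56-53$. Hence $c_d\le d^{-9}$.

(d) All the heights are $O(n^{d-1})$. By (c) and the proof of (b), round normals contribute at most the stated amount. Suppose that $\xi$ is not round and $|\xi|\le H$. By Proposition~\ref{facts}(b,c), some integer vector has distance $O(1/n')$, but not zero, from $\RR\xi$. So $\xi$ lies in a primitive lattice of rank two and determinant $D=O(H/n')$. Such a lattice has $O(1+H^2/D)=O(H^2/D)$ primitive vectors of norm at most $H$. Summing dyadically over $D$ with Proposition~\ref{facts}(d), there are $O(H^2(H/n')^{d-1})$ choices for $\xi$. By (a), those with $H/2<|\xi|\le H$ contribute $O(\min\{1,H/(n')^{d-1}\})$. The sum of this over dyadic $H=O(n^{d-1})$ is $O(\log\log n)$.
\end{proof}

We now separate the degenerate configurations that have small codegrees from the others. A \emph{circuit} is a minimal affinely dependent set. It has $q+1$ points and spans a $(q-1)$-flat, for some $2\le q\le d$, and removing any one point does not change its span.

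\begin{definition}[clean set]
Two points of $V$ are \emph{tied} if they lie on two common short hyperplanes. Let $N(x)$ be the set of points tied to $x$, including $x$ itself. An \emph{edge} is a circuit in $V$ that has no two distinct tied points and whose span is not a short hyperplane. An \emph{obstruction} is a pair of distinct tied points, an edge, or a set of $d+1$ points of $V$ on a short hyperplane that is not a slice. A set is \emph{clean} if it contains no obstruction.
\end{definition}

Any $d+1$ points on a hyperplane contain a circuit. Hence \emph{a clean set with at most $d$ points in each slice is in general position}. Note also that
\begin{equation}\label{eq:tied}
p|N(x)|=O(pM^{2d}n^{d-2})=O(n^{-1/3}).
\end{equation}
The letters $e,e'$ will always denote edges.

\begin{lemma}\label{degrees}
Let $x,x'\in V$ be distinct, and let $U\subseteq V$ have at least two points. Then
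\[
\text{\rm(a)}\ \sum_{e\ni x}p^{|e|-1}\le\lambda\log n,\qquad
\text{\rm(b)}\ \sum_{e\supsetneq U}p^{|e\setminus U|}=O\Big(\frac{\log n}M\Big),\qquad
\text{\rm(c)}\ \sum_Ip^{|I|}=O\Big(\frac1M\Big),
\]
where the last sum is over $I\subseteq V\setminus\{x,x'\}$ such that $I\cup\{x\}$ and $I\cup\{x'\}$ are both edges.
\end{lemma}
\begin{proof}
First consider circuits of size $q+1\le d$ that extend a given non-empty set by $r\ge1$ points. For each of them, the projection to some $q$ coordinates is injective on its span. The projected circuit spans a hyperplane of $\RR^q$, whose normal lies in a fixed sublattice of $\ZZ^q$ of rank $r$. This lattice has $O(H^r)$ vectors of norm at most $H$, so by Lemma~\ref{planes}(a) there are $O(n^{(q-1)r}\log n)$ possible projections. The projection determines the affine dependence, all of whose coefficients are non-zero. This leaves at most $n^{r-1}$ choices in each of the other $d-q$ coordinates. After multiplying by $p^r$ we get $O(n^{q-d}\log n)$. So edges of size at most $d$ contribute $O(n^{-1}\log n)$ to each of the three sums.

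Each remaining edge spans a hyperplane whose primitive normal $\xi$ satisfies $M<|\xi|=O(n^{d-1})$. Part (a) follows from Lemma~\ref{planes}(d).

For (b), we may assume that $U$ is affinely independent and has no tied pair. The integer vectors orthogonal to all differences of points of $U$ form a lattice of rank $r=d+1-|U|$. By Lemma~\ref{planes}(a), the sum is $O(\sum|\xi|^{-r})$, over the normals $\xi$ as above in this lattice. If $r=1$, there are at most two terms, each less than $1/M$. If $r\ge2$, then $\ell_2>M$ because $U$ has no tied pair. So for $H\ge M$ the lattice has $O(H^r/M)$ vectors of norm at most $H$, and dyadic summation gives (b).

In (c), the normal of the span of $I$ lies in the lattice $(x-x')^\perp\cap\ZZ^d$ of rank $d-1$. In this lattice, $\sum_{|\xi|>M}|\xi|^{-d}=O(1/M)$.
\end{proof}

Splitting according to $e\cap W$, we deduce that for every set $W\ni x$ of bounded size,
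\begin{equation}\label{eq:pinned}
\sum_{e\ni x}p^{|e\setminus W|}=O(\log n),\qquad
\sum_{e\not\subseteq W,\ |e\cap W|\ge2}p^{|e\setminus W|}=O\Big(\frac{\log n}M\Big).
\end{equation}

\section{Proof of Theorem \ref{approx}}\label{sec:approx}

We prove a stronger statement, which also prepares the switches.

\begin{definition}[switch]\label{switch}
Let $a\in V$ and $z=(z^1,\dots,z^{d-1})\in V^{d-1}$. Put $z^0=a$, and define points $u^1,\dots,u^d$ by
\[
u^l_i=z^{i-l}_i\qquad\text{(indices modulo $d$)}.
\]
Every slice contains equally many terms of $(u^1,\dots,u^d)$ and of $(z^0,\dots,z^{d-1})$. The point $u^l$ takes one coordinate from each $z^k$, and lies in the slice $E_l=\{x:x_l=a_l\}$.

Call a hyperplane $F$ \emph{large} if $|F|>(1-1/\log n)n^{d-1}$. The tuple $z$ is \emph{admissible} for $a$ if no two of the points $u^l$ lie on a common short hyperplane, and no $u^l$ lies on a large short hyperplane other than a slice. Given $S\subseteq V$, an admissible tuple $z\in S^{d-1}$ is \emph{open} if, for each $l$, we have $u^l\notin S$ and $S\cup\{u^l\}$ is clean.
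\end{definition}

By Lemma~\ref{planes}(b), a large short hyperplane has height less than $\sqrt3$, so its normal is $\mathbf e_i$ or $\mathbf e_i\pm\mathbf e_j$. Thus each point lies on at most $d^2$ of them, and only $O(n/\log n)$ of them are not slices. If $z$ is uniform in $V^{d-1}$, then the points $u^l$ are independent and uniform in their slices. It follows that a $1-o(1)$ fraction of all tuples are admissible.

A list of slices is \emph{deficient} for $S$ if each slice $E$ appears in it at most $d-|S\cap E|$ times.

\begin{proposition}\label{robust}
There is a random set $S\subseteq V$ with the following properties.
\begin{enumerate}
\item Always, $S$ is clean, has at most $d$ points in each slice, and satisfies $|S|\ge dn-\tau n\log n$.
\item Always, every $a\in V$ has at least $n^{d-1}/L^d$ open tuples.
\item For every $U\subseteq V$ and every list of $k$ slices, the probability that $U\subseteq S$ and the list is deficient is $O_{|U|,k}(p^{|U|}\tau^k)$.
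\end{enumerate}
\end{proposition}

Theorem~\ref{approx} follows from (1). We begin with some crude estimates that hold even for a set $K$ times denser than ours.

\begin{definition}[sparse set]
For $S\subseteq V$ put $\nu(v)=\one[v\in S]+p$. Put $D(x,x)=0$, and for distinct $x,x'\in V$ put
\[
D(x,x')=\sum_{e\ni x,x'}\ \prod_{v\in e\setminus\{x,x'\}}\nu(v),\qquad
D_2(x,x')=\sum_{e\ni x,\ e'\ni x'}\ \sum_{z\in(e\cap e')\setminus\{x,x'\}}p\prod_{v\in(e\cup e')\setminus\{x,x',z\}}\nu(v).
\]
Here $e=e'$ is allowed. We say that $S$ is \emph{sparse} if for all distinct $x,x'\in V$:
\begin{enumerate}
\item[(D1)] $D(x,x')\le K^d$ and $p\sum_{z\in V}D(x,z)\le K^d$;
\item[(D2)] $p\sum_{z\in F}D(x,z)\le\gamma\mu(F)$ for every short hyperplane $F$;
\item[(D3)] $\sum_{z\in E}D(x,z)\le\gamma n^{d-2}$ whenever $E=\{z:z_i=c,\ z_j=x_j\}$ with $i\ne j$ and $c\ne x_i$;
\item[(D4)] $D_2(x,x')\le\gamma$.
\end{enumerate}
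\end{definition}

\begin{lemma}\label{sparse}
A $Kp$-spread random subset of $V$ is sparse w.v.h.p.
\end{lemma}
\begin{proof}
We expand the products and apply Proposition~\ref{moment} with $n^\varepsilon=K^{1/2}$. In checking its hypothesis we may assume that $x,x'\in W$. Each factor $\nu(v)$ is replaced by at most $2$ if $v\in W$, and by at most $2Kp$ otherwise.

For a flat $E$, the sum $\sum_{z\in E}D(x,z)$ thus becomes
\[
O(K^{d-1})\sum_{z\in E\setminus\{x\}}\ \sum_{e\ni x,z}p^{|e\setminus(W\cup\{z\})|}.
\]
For $E=\RR^d$ the double sum is $O(p^{-1}\log n)$, and for $E=\{x'\}$ it is $O(1)$, by \eqref{eq:pinned}. This gives (D1).

Now let $E$ be a flat as in (D2) or (D3). The span of $E\cup\{x\}$ contains a short hyperplane, so the span of an edge through $x$ cannot contain $E$. Terms with $e\not\subseteq W\cup\{z\}$ contribute $O(|E|\log n/M)$ to the double sum. In any other term, $z$ lies in the span of $e\setminus\{z\}\subseteq W$, which is one of $O(1)$ flats not containing $E$. These terms contribute $O(n^{\dim E-1})$. Together with \eqref{eq:param}, Lemma~\ref{planes}(b) and $\mu(F)\ge1/M$, this gives (D2) and (D3).

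For (D4), it suffices to show that $\sum_{e,e',z}p^{1+|(e\cup e')\setminus(W\cup\{z\})|}=O(\log^2n/M)$. Terms with $z\in W$ contribute $O(p\log^2n)$ by \eqref{eq:pinned}. The other terms equal $p^{|(e\cup e')\setminus W|}$. If $e'\not\subseteq W\cup e$, we sum first over $e'$, which meets $W\cup e$ in both $x'$ and $z$, and then over $e$. By \eqref{eq:pinned} the result is $O(\log^2n/M)$. The case $e\not\subseteq W\cup e'$ is symmetric. Otherwise $e\setminus W=e'\setminus W\ne\emptyset$, so each edge determines the other up to $O(1)$ choices. We then use \eqref{eq:pinned} if one of them has two points in $W$, and Lemma~\ref{degrees}(c) if neither does.
\end{proof}

\textbf{The process.} A short hyperplane meeting $V$ is \emph{heavy} if its height is at most $d^{11}$, and \emph{medium} otherwise. Medium hyperplanes have $\mu(F)\le2d^{-10}$. Split the grid points of each heavy hyperplane arbitrarily into $d$ \emph{slots}, whose sizes differ by at most one. A \emph{block} is a slot or the set of grid points of a medium hyperplane. Each block $b$ remembers its hyperplane $F$, and we put $\mu(b)=\mu(F)$.

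We build a set $S_t$ in continuous time $0\le t\le t_*:=1-\tau$, starting from $S_0=\emptyset$. Slots are always \emph{active}, and a medium block is active once it contains at least $d-1$ points of $S_t$. Put
\[
C_t(x)=\{y\ne x:\text{some edge $e\ni x,y$ satisfies }e\setminus\{x,y\}\subseteq S_t\}.
\]
We follow three kinds of \emph{particles} $\alpha$, each with a \emph{killing set} $B_t(\alpha)\subseteq V$.
\begin{itemize}
\item For each point $x\in V$, the set $B_t(x)$ is the union of $N(x)$, $C_t(x)$, and all active blocks containing $x$.
\item Each point $x$ has a \emph{ghost} $\hat x$. The set $B_t(\hat x)$ is the same union with the slots of slices left out.
\item For each block $b$, the set $B_t(b)$ is $b$ if $b$ is active, and is empty otherwise.
\end{itemize}
All particles start alive. A particle dies when a point of its current killing set is chosen. Define
\[
X_t(\alpha)=\one[\alpha\text{ is alive at time }t]\cdot\exp\Big(\int_0^tw_s(B_s(\alpha))\,ds\Big),\qquad w_t(x)=pX_t(x),
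\]
where $w_t(A)=\sum_{x\in A}w_t(x)$. Each point $x$ is chosen, that is, added to $S_t$, at rate $w_t(x)$. Between choices, the weights solve a polynomial system of differential equations, and we will stop before they can blow up. We often omit the subscript $t$.

Observe that $y\in B(x)$ if and only if $x\in B(y)$, and that $y\in B(\hat x)$ if and only if $x\in B(\hat y)$. A chosen point dies, and a live point has a live ghost. Each slot receives at most one point and each medium hyperplane at most $d$. Just before the last point of a tied pair or an edge could be chosen, it is already dead. So $S_t$ is clean and has at most $d$ points in each slice. For the same reasons,
\begin{equation}\label{eq:ghost}
\text{if $\hat x$ is alive, then $x\notin S_t$ and $S_t\cup\{x\}$ is clean.}
\end{equation}

For a block $b$, put $Y_t(b)=w_t(b)/X_t(b)$ while $b$ is alive, and freeze this quantity just before $b$ dies. We stop at the first time $T$ at which one of the following conditions fails, or at $T=t_*$ if none does. In the latter case the process \emph{succeeds}.
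\begin{enumerate}
\item[(G1)] $X_t(x)<K$ for every $x\in V$.
\item[(G2)] $S_t$ is sparse.
\item[(G3)] $\big|Y_t(b)-p|b|\big|<\delta\mu(b)$ for every block $b$.
\item[(G4)] If $\hat x$ is alive, the active medium hyperplanes $F\ni x$ satisfy $\sum\mu(F)<2\lambda\log n$.
\item[(G5)] If $\hat x$ is alive, then $\int_0^tw_s(C_s(x))\,ds<3\lambda\log n$.
\end{enumerate}

\begin{lemma}\label{weights}
For $t<T$, every medium hyperplane satisfies $w(F)\le(1+1/d)\mu(F)$. For $t\le T$, condition {\rm(G1)} holds, and $X(\hat u^l)\le L$ for every point $u^l$ arising from an admissible tuple. If the process succeeds, every slot $\sigma$ of a slice with $\sigma\cap S_{t_*}=\emptyset$ has $X_{t_*}(\sigma)\ge1/(2\tau)$.
\end{lemma}
\begin{proof}
While a block $b$ is alive, the derivative of $1/X(b)$ is $-Y(b)$ if $b$ is active and $0$ otherwise. For a live medium block $F$, (G3) and Lemma~\ref{planes}(b) give $Y(F)\le(1+o(1))\mu(F)$. Hence $1/X(F)\ge1-4d^{-10}$, and the first claim follows. (If $F$ is dead then $w(F)=0$.)

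For a live slot $\sigma$ of a hyperplane $F$, we get
\[
1/X_t(\sigma)=1-t|F|/n^{d-1}+O(\delta).
\]
This proves the last claim. It also shows that $X(\sigma)\le2/\tau$, and that $X(\sigma)\le2\log n$ unless $F$ is large.

By \eqref{eq:tied}, (G5) and (G4), the set $N(x)$, the set $C(x)$ and the medium blocks contribute at most $o(1)$, $3\lambda\log n$ and $4\lambda\log n$ to the exponent in $X(x)$ or $X(\hat x)$. Each of the $O(1)$ slots $\sigma$ in the definition of the killing set contributes at most $\log X(\sigma)$. Thus $X(x)\le n^{7\lambda+o(1)}\tau^{-d^2}<K$ and $X(\hat u^l)\le n^{7\lambda+o(1)}\le L$.
\end{proof}

\begin{lemma}\label{overlap}
The following hold for $t<T$ and $x\in V$.
\begin{enumerate}
\item[(a)] If $\hat x$ is alive, the active blocks $b\ni x$ satisfy $\sum\mu(b)=O(\log n)$, and $w(B(x))=O(K^{d+1})$.
\item[(b)] A block $b$ satisfies $p|B(x)\cap b|\le2\gamma\mu(b)$, unless it is active and contains $x$. Every slice $E$ satisfies $p|B(\hat x)\cap E|\le2\gamma\mu(E)$.
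\item[(c)] If $x,x'$ are live points that are not tied and share no slot, then $w(B(x)\cap B(x'))\le d^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $w\le Kp$ pointwise, and $D(x,z)\ge1$ for $z\in C(x)$. So (a) follows from (G4), (D1) and \eqref{eq:tied}.

In (b), the set $C(x)$ contributes at most $\gamma\mu(b)$ by (D2). The set $N(x)$ and the blocks through $x$ belonging to other hyperplanes contribute $O(n^{-1/3})=o(\gamma\mu(b))$. Other blocks of the same hyperplane are disjoint from $b$. The same argument applies to $E$.

In (c), the set $N(x)\cup N(x')$ has weight $o(1)$, and $w(C(x)\cap C(x'))\le KD_2(x,x')=o(1)$. By (a) and (b), the active blocks containing exactly one of $x,x'$ contribute $O(K\gamma\log n)=o(1)$. At most one block contains both points. It is medium, so it has weight at most $4d^{-10}$.
\end{proof}

Put $m_t(z)=\one[z\in S_t]+(t_*-t)w_t(z)$. We have $m(z)\le\min\{1,K\nu(z)\}$, and $m(z)\le Kp$ if $z\notin S_t$. The next identity will be used three times.

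\begin{lemma}\label{drift}
Let $U\subseteq V$, let $\mathcal A$ be a set of ghosts and slots, and put $\Pi=\prod_{z\in U}m(z)\prod_{\alpha\in\mathcal A}X(\alpha)$. Write $\Pi^y$ for this product with the factor $m(y)$ omitted. Suppose that $t<T$ and $\Pi_t>0$. Put $J=U\setminus S_t$, and let $J^*$ be the set of $y\in J$ that lie in the killing set of another member of $J\cup\mathcal A$. Then the drift of $\Pi$ is
\[
\omega\Pi-\sum_{y\in J^*}w(y)\Pi^y,\qquad\text{where}\quad0\le\omega\le\sum_{\{\alpha,\beta\}\subseteq J\cup\mathcal A,\ \alpha\ne\beta}w(B(\alpha)\cap B(\beta)).
\]
Once $\Pi$ vanishes it remains zero.
\end{lemma}
\begin{proof}
Let $\alpha$ range over $J\cup\mathcal A$. Between choices, the derivative of $\Pi$ is $\Pi\sum_\alpha w(B(\alpha))-\sum_{y\in J}w(y)\Pi^y$. Choosing $y\in\bigcup_\alpha B(\alpha)$ sends $\Pi$ to $\Pi^y$ if $y\in J\setminus J^*$, and to zero otherwise. Other choices do not change $\Pi$. So the formula holds with $\omega=\sum_\alpha w(B(\alpha))-w(\bigcup_\alpha B(\alpha))$.
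\end{proof}

\begin{lemma}\label{success}
The process succeeds with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Condition (G1) holds at time $T$ by Lemma~\ref{weights}. We check the others in turn.

\textbf{Sparseness.} Up to time $T$, each point is chosen at rate at most $Kp$. We can therefore generate the process by thinning independent Poisson clocks of rate $Kp$. Hence $S_T$ is $Kp$-spread, and (G2) holds w.v.h.p.\ by Lemma~\ref{sparse}.

\textbf{Blocks.} For $x\in b$ we have $B(b)\subseteq B(x)$. The term $w(x)/X(b)$ of $Y(b)$ grows at relative rate $w(B(x)\setminus B(b))$, and it drops to zero at the same rate. So $Y(b)$ is a martingale starting at $p|b|$. Choosing $y\in B(b)$ only freezes it. Choosing any other $y$ changes it by at most $Kp|B(y)\cap b|\le2K\gamma\mu(b)$, by Lemma~\ref{overlap}(b). Its activity is at most $\sum_{x\in b}w(x)w(B(x))=O(K^{d+2}\mu(b))$. Thus $Y(b)/\mu(b)$ is tame, and (G3) holds w.v.h.p.

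\textbf{Medium hyperplanes.} Fix $x$. While $\hat x$ is alive, $S_t$ avoids $N(x)$. The sets $F\setminus N(x)$, for medium $F\ni x$, have no grid points in common, and they receive points at rates at most $(1+1/d)\mu(F)$. Their counts are therefore jointly dominated by independent Poisson variables $P_F$ with these means. We have $\PP[P_F\ge d-1]\le\ee\,\mu(F)^{d-1}/(d-1)!$. By Lemma~\ref{planes}(c), the sum $\sum_F\mu(F)\one[P_F\ge d-1]$ has mean at most $\ee\,d^{-8}\log M+O(1)\le\lambda\log n$. Its terms are at most $2d^{-10}$. By the Chernoff bound, it reaches $2\lambda\log n$ with probability at most $\exp(-d^{10}\lambda\log n/6)=n^{-d^2/6}$. A union bound over $x$ deals with (G4).

\textbf{Edges.} Fix $x$. Let $\mathcal I$ be the family of sets $e\setminus\{x\}$, for $e\ni x$, that have no two points in a common slot. Put
\[
Z_t=\sum_{I\in\mathcal I,\ I\not\subseteq S_t}\ \prod_{z\in I}m_t(z).
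\]
We stop $Z$ when $\hat x$ dies. If this happens because $x$ itself is chosen, we suppress the final jump; this adds at most $KpZ=o(Z)$ to the drift. We have $Z_0\le\lambda\log n$ by Lemma~\ref{degrees}(a), and $Z\le K^dp\sum_zD(x,z)\le K^{2d}$ for $t<T$.

By Lemmas~\ref{drift} and~\ref{overlap}(c), a term with $|I\setminus S_t|\ge2$ has drift at most half its value. A term with $I\setminus S_t=\{y\}$ has drift $-w(y)$, because it leaves the sum when $y$ is chosen. Every live $y\in C(x)$ arises from such a term, since $S_t\cup\{y\}$ has no two points in a slot. Hence
\begin{equation}\label{eq:Zdrift}
\text{the drift of $Z$ is at most }Z-w(C(x)).
\end{equation}

Suppose that a live point $y\ne x$ is chosen. A term that increases contains $y$ and another unchosen point. The total increase is at most $K^dD_2(x,y)$, as one sees by taking $e'=e$ in the definition of $D_2$. A term that decreases contains a previously unchosen point $z\in B(y)$. The terms with $z\in C(y)$ have total value at most $K^dD_2(x,y)$. The remaining ones have total value at most
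\[
K^dp\sum_{z\in B(y)\setminus C(y)}D(x,z)=O(K^{2d}n^{-1/3}+K^d\gamma\log n),
\]
by \eqref{eq:tied}, (D1), (D2) and Lemma~\ref{overlap}(a). So all jumps are $O(K^{d+1}\gamma)$. Increases contribute at most $\sum_yw(y)K^{d-1}D(x,y)\le K^{2d}$ to the activity, and decreases contribute $O(K^{d+1}Z)$. Thus $Z$ is tame.

By \eqref{eq:Zdrift}, w.v.h.p.\ the following holds for all $t\le T$ at which $\hat x$ is alive:
\[
Z_t+\int_0^tw_s(C_s(x))\,ds\le\lambda\log n+1+\int_0^tZ_s\,ds.
\]
Gr\"onwall's inequality bounds the left side by $\ee(\lambda\log n+1)<3\lambda\log n$. This gives (G5).
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{robust}}]
Run the process and put $S=S_T$.

\textbf{Open tuples.} Fix $a\in V$, and put
\[
A_t=\sum_{z\text{ admissible}}\ \prod_{k=1}^{d-1}m_t(z^k)\prod_{l=1}^dX_t(\hat u^l).
\]
In an admissible tuple, the points $z^0,\dots,z^{d-1}$ differ pairwise in every coordinate, since the same is true of the points $u^l$. We have $A_0=(1-o(1))(dn)^{d-1}$. The product of the ghost factors is at most $L^d\le K^d$. The sum of $m$ is $O(K)$ over any slice and $O(Kn)$ over $V$. In particular $A=O(K^{2d}n^{d-1})$.

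We bound the negative part of the drift in Lemma~\ref{drift}. Fix $k$ and a live point $y=z^k$, and sum $\Pi^y$ over the tuples for which $y\in J^*$. Those in which another unchosen $z^j$ lies in $B(y)$ contribute $O(K^dK^{d+1}(Kn)^{d-3})$, by Lemma~\ref{overlap}(a). In the others, some $u^l$ lies in $B(\hat y)\cap E$, where
\[
E=\{x:x_l=a_l,\ x_{l+k}=y_{l+k}\}\qquad\text{and}\qquad a_l\ne y_l.
\]
The only hyperplane containing $E$ and $y$ is a slice, and every point of $B(\hat y)\setminus C(y)$ lies on some other short hyperplane through $y$. So (D3) gives $|B(\hat y)\cap E|\le\gamma n^{d-2}+O(M^dn^{d-3})$. Fixing $u^l$ confines each remaining $z^j$ to a slice, so these tuples contribute $O(K^{2d}\gamma n^{d-2})$. Since $w(V)=O(Kn)$, the drift of $A$ is at least $-O(K^{2d+1}\gamma n^{d-1})=-o(n^{d-1})$.

Now suppose that a point $y$ is chosen. The terms with a previously unchosen $z^j\in B(y)$, including those with $z^j=y$, change by $O(K^{3d}n^{d-2})$ in total. The terms with some $u^l\in B(\hat y)\cap E_l$ have total value $O(K^{2d}\gamma n^{d-1})$, by Lemma~\ref{overlap}(b). No other terms change. Increases contribute $O(K^{2d}n^{d-1})$ to the activity, and decreases contribute $O(K^{d+1}A)$. So $A/n^{d-1}$ is tame, and w.v.h.p.\ $A_T\ge n^{d-1}$ for every $a$.

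If the process succeeds, then $m_T$ is the indicator of $S$. By \eqref{eq:ghost}, each non-zero term of $A_T$ then comes from an open tuple. Each term is at most $L^d$, so (2) follows.

\textbf{Spreadness.} If a list of $k$ slices is deficient, then its entries have $k$ distinct slots that avoid $S$. There are at most $d^k$ choices for this set $\mathcal A$ of slots, and we fix one. We may assume that no two points of $U$ are tied or share a slot, and that $U$ avoids the slots in $\mathcal A$, since otherwise the event in question is impossible.

Consider the product $\Pi$ of Lemma~\ref{drift}. By Lemma~\ref{overlap}(b,c), and because distinct slots share at most $n^{d-2}$ points, we have $\omega=O_{|U|,k}(1)$. Hence $\EE\Pi_T=O_{|U|,k}(p^{|U|})$. If the process succeeds, $U\subseteq S$, and the slots in $\mathcal A$ avoid $S$, then $\Pi_T\ge(2\tau)^{-k}$ by Lemma~\ref{weights}. Markov's inequality gives
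\begin{equation}\label{eq:spread}
\PP[\text{success},\ U\subseteq S,\ \text{the list is deficient}]=O_{|U|,k}(p^{|U|}\tau^k).
\end{equation}
Taking $U=\emptyset$ and $k=1$ shows that $\EE[(dn-|S|)\one[\text{success}]]=O(\tau n)$. So, by Lemma~\ref{success} and Markov's inequality, with probability $1-o(1)$ the process succeeds and $S$ satisfies (1) and (2). We condition on this event. Then (3) follows from \eqref{eq:spread}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

Sample $S$ from Proposition~\ref{robust} and put $r=dn-|S|$. As a deterministic function of $S$, choose a sequence $a(1),\dots,a(r)\in V$ with exactly $d-|S\cap E|$ terms in each slice $E$. This can be done separately in each coordinate.

We maintain a set $P_j\subseteq S$ of \emph{old} points and a set $R_j$ of \emph{new} points, starting from $P_0=S$ and $R_0=\emptyset$. We also write $z$ and $u$ for the sets $\{z^1,\dots,z^{d-1}\}$ and $\{u^1,\dots,u^d\}$ of Definition~\ref{switch}. Openness always refers to the original set $S$. At step $j\le r$, an open tuple for $a(j)$ is \emph{valid} if
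\[
z\subseteq P_{j-1},\qquad u\cap R_{j-1}=\emptyset,\qquad\text{and}\qquad(P_{j-1}\setminus z)\cup R_{j-1}\cup u\text{ is clean}.
\]
If there are fewer than $n^{d-1}/(2L^d)$ valid tuples, we abort. Otherwise we choose one uniformly at random, and set $P_j=P_{j-1}\setminus z$ and $R_j=R_{j-1}\cup u$. If step $j$ is not carried out, because we have aborted or because $j>r$, we put $P_j=R_j=\emptyset$.

Step $j$ increases the number of points in each slice through $a(j)$ by one, and it preserves the number in every other slice. So no slice ever has more than $d$ points. If we never abort, then $P_r\cup R_r$ consists of $dn$ points in general position.

The $d$ points added in one step are highly dependent given $S$. The next lemma says that this dependence is harmless once we also average over $S$. Put $\rho=\tau L^d$.

\begin{lemma}\label{joint}
For all $U,U'\subseteq V$, uniformly in $j$,
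\[
\PP[U\subseteq P_j,\ U'\subseteq R_j]=O_{|U|,|U'|}\big(p^{|U|}(\rho p)^{|U'|}\big).
\]
\end{lemma}
\begin{proof}
We take a union bound over the partition of $U'$ into groups of points added at the same step, and over the index $l$ of each point $v\in U'$ within its switch. There are $O_{|U'|}(1)$ choices. The slices $\{x:x_l=v_l\}$, for $v\in U'$, must form a deficient list for $S$.

A group of $g$ points determines $g$ coordinates of each entry of the tuple $z$ used at its step. This leaves at most $n^{(d-1)(d-g)}$ choices for the tuple. The entries of all these tuples must lie in $S$. They are distinct from one another and from the points of $U$, because they get removed. So in Proposition~\ref{robust}(3), the set $U$ contributes $p^{|U|}$ and each group contributes $p^{d-1}\tau^g$.

Given $S$, there are at most $d$ possible steps for each group, because each slice contains at most $d$ terms of $a(1),\dots,a(r)$. At any step, conditionally on the past, a prescribed tuple is chosen with probability at most $2L^dn^{1-d}$. Altogether, a group of size $g$ contributes a factor
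\[
O\big(n^{(d-1)(d-g)}\cdot p^{d-1}\tau^g\cdot L^dn^{1-d}\big)=O(L^d\tau^gp^g)=O((\rho p)^g).\qedhere
\]
\end{proof}

\begin{lemma}\label{spoiled}
Fix $a\in V$ and $j\ge0$. Call an admissible tuple $z\in P_j^{d-1}$ \emph{spoiled} if some obstruction $I\subseteq(P_j\setminus z)\cup R_j\cup u$ meets $u$, and either $|I\cap u|\ge2$ or $I\setminus u$ meets $R_j$. Then w.v.h.p.\ at most $\rho Ln^{d-1}$ tuples are spoiled.
\end{lemma}
\begin{proof}
Regard $(P_j,R_j)$ as a subset of $V\times\{\text{old},\text{new}\}$. By Lemma~\ref{joint} it is $\pi$-spread, where $\pi$ is $p$ on old points and $\rho p$ on new points. We apply Proposition~\ref{moment} to the number of realised configurations of the following kind: an admissible tuple $z$ of old points, an obstruction $I$ that meets $u$ and avoids $z$, and a labelling of $I\setminus u$ as old or new, with at least one new label if $|I\cap u|=1$.

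We may take the set in Proposition~\ref{moment} to be $W\times\{\text{old},\text{new}\}$, for a set $W\subseteq V$ of bounded size. It suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{z\text{ admissible}}p^{|z\setminus W|}\,\Phi(z)=O(\rho n^{d-1}\log n),\qquad\text{where}\quad\Phi(z)=\sum_{I,\text{ labels}}\pi^{I\setminus(u\cup W)}.
\end{equation}
We always have $\Phi(z)=O(M^d)$. Indeed, tied pairs contribute $O(1)$, edges contribute $O(\log n)$ by \eqref{eq:pinned}, and each short hyperplane meeting $u$ contributes $O(1)$.

\textbf{Exceptional tuples.} Call $z$ \emph{exceptional} if at least one of the following holds:
\begin{enumerate}
\item[(i)] $z$ meets $W$;
\item[(ii)] some $u^l$ lies on a short hyperplane other than $E_l$ that meets $W$;
\item[(iii)] some edge that meets $u$ is contained in $u\cup W$.
\end{enumerate}
The sum of $p^{|z\setminus W|}$ over tuples of type (i) is $O(n^{d-2})$. For uniform $z\in V^{d-1}$, the points $u^l$ are independent and uniform in their slices, so (ii) has probability $O(M^d/n)$. In (iii), some $u^l$ lies in a flat spanned by other points of $u\cup W$. This flat is the span of an edge, so it does not contain $E_l$. Hence (iii) has probability $O(1/n)$. In total, exceptional tuples contribute $O(M^{2d}n^{d-2})=o(\rho n^{d-1})$ to \eqref{eq:goal}.

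\textbf{Other tuples.} Let $z$ be admissible and not exceptional, and consider the obstructions $I\ni u^l$. If $I\cap(u\cup W)=\{u^l\}$, then some point of $I\setminus(u\cup W)$ is labelled new. Such terms contribute $O(\rho\log n)$ to $\Phi(z)$, by \eqref{eq:tied}, Lemma~\ref{degrees}(a) and Lemma~\ref{planes}(b,c). Otherwise $I$ contains a second point of $u\cup W$. Admissibility and the failure of (ii) force $I$ to be an edge, and the failure of (iii) gives $I\not\subseteq u\cup W$. By \eqref{eq:pinned}, these terms contribute $O(\log n/M)=o(\rho)$. So $\Phi(z)=O(\rho\log n)$. Since $p|V|=dn$, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
With positive probability, the conclusion of Lemma~\ref{spoiled} holds for all $a\in V$ and all $j\le dn$. We show that in this case we never abort. Suppose that $j<r$ steps have been carried out, and consider the open tuples for $a(j+1)$. There are at least $n^{d-1}/L^d$ of them.

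Only $O(rn^{d-2})=O(\tau n^{d-1}\log n)$ of them contain a point that has been removed. Only $O(1)$ have $u\cap R_j\ne\emptyset$: each $E_l$ contains at most $d$ points of $R_j$, and each value of $u^l$ arises from at most $d^{d-1}$ tuples in $S^{d-1}$.

For any other invalid open tuple, the set $(P_j\setminus z)\cup R_j\cup u$ contains an obstruction. This obstruction meets $u$, because $P_j\cup R_j$ is clean. It is not contained in any of the sets $S\cup\{u^l\}$, because the tuple is open. So the tuple is spoiled. By \eqref{eq:param}, the number of invalid open tuples is therefore
\[
O\big((\tau\log n+\tau L^{d+1})n^{d-1}\big)=o(n^{d-1}/L^d),
\]
and step $j+1$ is carried out. After $r$ steps we have $dn$ points in general position.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\textbf{The first dimension with answer $dn$.} The number $350$ can be lowered somewhat by tuning the parameters, but we do not expect that it can be made small. The following reasoning is only heuristic. A typical linear form on a high-dimensional cube is approximately Gaussian, which replaces the constant $\sqrt2$ in Lemma~\ref{planes} by $\sqrt{6/\pi}$. A random set of $dn$ points should then contain about $(12\ee^3/d)^{d/2}\,n\log n$ degenerate $(d+1)$-tuples, up to factors polynomial in $d$. On the other hand, the logarithm of the number of sets of this size is $(1+o(1))d(d-1)n\log n$. Treating the degeneracies as independent, as in \cite{GuyK}, predicts a transition a little below $12\ee^3\approx241$. It would be very interesting to prove that $g_d(n)<dn$ for all large $n$ in even one dimension $d\ge2$.

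\textbf{Flats of higher codimension.} The value $k=d$ is critical for $f_{k,d,t}(n)$ for every $1\le t\le d-1$, and we have treated only $t=d-1$. For which other pairs $(d,t)$ is $f_{d,d,t}(n)=(1-o(1))dn^{d-t}$? We expect this to hold whenever $d$ is large in terms of $d-t$. An exact result would require a different completion step, since the axis-parallel constraints then describe a design (see \cite{GK,Six}).

\begin{thebibliography}{99}

\bibitem{KBall} K.~Ball, Cube slicing in $\RR^n$, \emph{Proc. Amer. Math. Soc.} 97 (1986), 465--473.

\bibitem{SBall} S.~Ball, On sets of vectors of a finite vector space in which every subset of basis size is a basis, \emph{J. Eur. Math. Soc.} 14 (2012), 733--748.

\bibitem{BB} P.~Bennett and T.~Bohman, A note on the random greedy independent set algorithm, \emph{Random Structures Algorithms} 49 (2016), 479--502.

\bibitem{BK} P.~Brass and C.~Knauer, On counting point-hyperplane incidences, \emph{Comput. Geom.} 25 (2003), 13--20.

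\bibitem{BMP} P.~Brass, W.~Moser, and J.~Pach, \emph{Research Problems in Discrete Geometry}, Springer, 2005.

\bibitem{Cas} J.~W.~S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{Git} \emph{A computer-assisted lower bound for the no-three-in-line problem}, version 0.2, GitHub repository \texttt{agolkjaoi/no-three-in-line-lean}, November 2026; as described in \cite{Pre}.

\bibitem{Dud} H.~E. Dudeney, \emph{Amusements in Mathematics}, Nelson, 1917.

\bibitem{vdG} S.~van de Geer, Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes, \emph{Ann. Statist.} 23 (1995), 1779--1801.

\bibitem{Six} A.~Ghosal, R.~Goenka, A.~Grebennikov, P.~Keevash, M.~Kwan, and H.~T. Pham, No-$(k+1)$-in-line problem for $k\ge3$, arXiv:2607.05255.

\bibitem{GGK} A.~Ghosal, R.~Goenka, and P.~Keevash, On subsets of lattice cubes avoiding affine and spherical degeneracies, arXiv:2509.06935.

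\bibitem{GK} A.~Grebennikov and M.~Kwan, No-$(k+1)$-in-line problem for large constant $k$, arXiv:2510.17743.

\bibitem{GuyK} R.~K. Guy and P.~A. Kelly, The no-three-in-line problem, \emph{Canad. Math. Bull.} 11 (1968), 527--531.

\bibitem{HJSW} R.~R. Hall, T.~H. Jackson, A.~Sudbery, and K.~Wild, Some advances in the no-three-in-line problem, \emph{J. Combin. Theory Ser. A} 18 (1975), 336--341.

\bibitem{Henk} M.~Henk, Successive minima and lattice points, \emph{Rend. Circ. Mat. Palermo (2) Suppl.} 70 (2002), 377--384.

\bibitem{Joh} A.~Johansson, Asymptotic choice number for triangle free graphs, DIMACS technical report, 1996.

\bibitem{Kat} Y.~R. Katznelson, Singular matrices and a uniform bound for congruence groups of $\mathrm{SL}_n(\ZZ)$, \emph{Duke Math. J.} 69 (1993), 121--136.

\bibitem{KNS} B.~Kov\'acs, Z.~L. Nagy, and D.~R. Szab\'o, Settling the no-$(k+1)$-in-line problem when $k$ is not small, arXiv:2502.00176.

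\bibitem{KSSS} M.~Kwan, A.~Sah, M.~Sawhney, and M.~Simkin, High-girth Steiner triple systems, \emph{Ann. of Math.} 200 (2024), 1059--1156.

\bibitem{Pre} T.~Prellberg, A discrete wavefront construction for the no-three-in-line problem, arXiv:2612.12629.

\bibitem{Roth} K.~F. Roth, On a problem of Heilbronn, \emph{J. London Math. Soc.} 26 (1951), 198--204.

\bibitem{Sch} W.~M. Schmidt, Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height, \emph{Duke Math. J.} 35 (1968), 327--339.

\bibitem{SL} M.~Simkin and Z.~Luria, A lower bound for the $n$-queens problem, \emph{Proceedings of SODA 2022}, 2185--2197.

\end{thebibliography}

\end{document}
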